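\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{exam}[theo]{Example}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cnt}{\operatorname{Cnt}}
\newcommand{\cInt}{\overline{\operatorname{Int}}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{Locally Compact Amenable Group Actions on Arbitrary Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the centrally free actions of a second countable locally compact amenable group on a factor $M$ with separable predual, up to strong cocycle conjugacy. The complete invariant is the induced homomorphism into $\Aut(M)/\cInt(M)$, and we determine its range. Without any freeness assumption, we classify actions relative to the normal subgroup which fixes all equicontinuous central sequences. These results extend theorems of Shimada and Nishihara.
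\end{abstract}

\maketitle

\section{Introduction}
A basic principle in the classification of group actions on factors is that an action which is free on central sequences is determined by its class modulo approximately inner automorphisms. It goes back to Connes \cite{C}, and for countable amenable groups acting on McDuff factors it is a theorem of Ocneanu \cite{O} (see also \cite{Ma}). Masuda--Tomatsu \cite{MT} proved it for flows with Kishimoto's Rohlin property \cite{Ki}, and Shimada \cite{S} for Rohlin actions of locally compact abelian groups on factors. Recently Nishihara treated compact groups \cite{N1} and amenable groups with a compact open subgroup \cite{N2}. In the latter work the hypothesis is \emph{central freeness}, that is, faithfulness on the equicontinuous central sequence algebra. For flows on factors this is equivalent to the Rohlin property \cite[Theorem 7.8]{MT}. These results do not cover the Heisenberg group, the $ax+b$ group or the Euclidean motion groups. In their work on flows, Houdayer--Marrakchi \cite{HM} single out the uniqueness of Rohlin actions of general amenable groups as an open problem.

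In this paper, we prove the principle for all second countable locally compact amenable groups and all factors $M$ with separable predual (Theorem \ref{main}). The group need not be unimodular, and the factor need not be injective, semifinite or McDuff. We also determine the range of the invariant. For instance, if $M$ is McDuff, then every continuous homomorphism into $\Aut(M)/\cInt(M)$ comes from exactly one class of centrally free actions. We then remove the freeness hypothesis. An action of $G$ has a \emph{central kernel} $N$, the subgroup fixing all equicontinuous central sequences. If $G/N$ is amenable, the action is determined by its restriction to $N$ and by the action of $G$ on $M\rtimes N$, taken modulo approximately inner automorphisms (Theorem \ref{rel}). Shimada's theorem is contained in the case where $G$ is abelian and $N$ is trivial. We do not classify the restrictions to $N$, and Theorem \ref{rel} gives no information when $N=G$.

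In Section \ref{pre}, we fix our conventions on central sequences and define the central kernel. Section \ref{cla} contains the two theorems and their proofs, together with a $2$-cohomology vanishing theorem. In Section \ref{ex}, we deduce a classification by characteristic invariants and give examples.

\section{Preliminary}\label{pre}

\subsection{Notations}
All von Neumann algebras except ultraproducts have separable preduals, and $R$ is the hyperfinite $\mathrm{II}_1$ factor. The letters $G$ and $Q$ denote second countable locally compact groups, and actions on von Neumann algebras are continuous. On each such group we fix a probability measure $m$ equivalent to the Haar measure.

Let $P$ be a von Neumann algebra in standard form on $H$, with modular conjugation $J$. By the canonical implementation \cite{H1}, we regard $\Aut(P)$ as a closed subgroup of the unitary group $U(H)$ with the strong topology. Thus $\Ad u=uJuJ$ and $\theta(x)=\theta x\theta^{-1}$. Fix a dense sequence $(\xi_i)_{i\ge1}$ in the unit sphere of $H$, and put
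\[
\rho(A,B):=\sum_{i\ge 1}2^{-i}\bigl(\|(A-B)\xi_i\|^2+\|(A^*-B^*)\xi_i\|^2\bigr),\qquad A,B\in U(H).
\]
Then $\rho\le 8$, and $\sqrt{\rho}$ is a complete metric for the topology of $U(H)$.

For a unital von Neumann subalgebra $M\subset P$, let $\cInt(P,M)$ be the closure of $\{\Ad u\mid u\in U(M)\}$ in $\Aut(P)$. Its elements restrict to elements of $\cInt(M)$. We write $[\theta]$ for the class of $\theta\in\Aut(M)$ in the Polish group
\[
\mathcal{O}(M):=\Aut(M)/\cInt(M).
\]
A \emph{Borel cocycle action} of $Q$ on $P$ is a pair of Borel maps $a\colon Q\to\Aut(P)$ and $c\colon Q^2\to U(P)$ such that
\[
a_qa_r=\Ad c(q,r)\,a_{qr},\qquad c(q,r)c(qr,t)=a_q(c(r,t))c(q,rt).
\]
Spaces $L^0$ of measurable maps carry the topology of convergence in measure. We use Borel sections of quotients of Polish groups without comment. We also use Moore's theorem \cite{Mo}: a Borel map from $G$ to a Polish group which is multiplicative almost everywhere on $G^2$ agrees almost everywhere with a continuous homomorphism.

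\subsection{Central Sequence Algebras}
We work with ordinary limits, so that Fatou's lemma is available. A bounded sequence $(x_n)$ in $P$ is \emph{centralizing} if $\|[x_n,\psi]\|\to0$ for all $\psi\in P_*$. Equivalently, $x_n\xi-Jx_n^*J\xi\to0$ for all $\xi\in H$. Such a sequence asymptotically commutes with each element of $P$ in the strong* topology. A sequence of unitaries $(u_n)$ is centralizing exactly when $\Ad u_n\to\id$.

Let $P_\infty$ be the $\mathrm{C}^*$-algebra of centralizing sequences modulo those tending to $0$ strongly*. The group $\Aut(P)$ acts on $P_\infty$. The kernel $\Cnt(P)$ of this action contains the inner automorphisms.

Let $M$ be a factor with a faithful normal state $\varphi$, and write $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. Every centralizing sequence satisfies
\begin{equation}\label{weak}
x_n-\varphi(x_n)1\to0\quad\text{weakly}.
\end{equation}
Hence $\|x\|_2:=\limsup_n\|x_n\|_\varphi$ is a norm on $M_\infty$ which is independent of $\varphi$ and invariant under $\Aut(M)$. It satisfies $\|x^*\|_2=\|x\|_2$ and $\|xy\|_2\le\|x\|\|y\|_2$.

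The unit ball of $M_\infty$ is complete for $\|\cdot\|_2$. Indeed, let $x^k$ be centralizing sequences of contractions with $\|x^k-x^{k+1}\|_2<2^{-k}$. If $k(n)\to\infty$ slowly enough, then $x=(x_n^{k(n)})_n$ is centralizing and $\|x-x^k\|_2\le2^{1-k}$ for all $k$.

\subsection{Central Freeness and Rohlin Systems}
We say that a Borel map $\theta\colon G\to\Aut(M)$ \emph{acts on $M_\infty$} if it induces a homomorphism $G\to\Aut(M_\infty)$. Actions and Borel cocycle actions have this property.

\begin{defi}
Let $M$ be a factor and let $\theta$ act on $M_\infty$. Let $M_{\infty,\theta}$ be the $\mathrm{C}^*$-algebra of all $x\in M_\infty$ for which $g\mapsto\theta_g(x)$ is $\|\cdot\|_2$-continuous. The central kernel of $\theta$ is the closed normal subgroup
\[
N(\theta):=\{g\in G\mid \theta_g(x)=x\text{ for all }x\in M_{\infty,\theta}\}.
\]
We call $\theta$ centrally free if $N(\theta)=\{e\}$.
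\end{defi}

Subsequences of elements of $M_{\infty,\theta}$ again belong to $M_{\infty,\theta}$.

We compare this definition with the usual one. Let $\alpha$ be an action and $\omega$ a free ultrafilter on $\mathbf{N}$. The algebra $M_\omega$ is defined like $M_\infty$, with limits along $\omega$. Its equicontinuous part $M_{\omega,\alpha}$ consists of those $(x_n)$ such that for each $\epsilon>0$ there is a neighborhood $U$ of $e$ with
\[
\bigl\{n\bigm| \textstyle\sup_{h\in U}\bigl(\|\alpha_h(x_n)-x_n\|_\varphi+\|\alpha_h(x_n^*)-x_n^*\|_\varphi\bigr)<\epsilon\bigr\}\in\omega .
\]

\begin{lemm}\label{compare}
For an action $\alpha$ on a factor $M$, the group $N(\alpha)$ is the kernel of the action of $G$ on $M_{\omega,\alpha}$.
\end{lemm}
\begin{proof}
Suppose that $g$ moves $(x_n)\in M_{\omega,\alpha}$. A diagonal selection gives a subsequence which is centralizing, equicontinuous at $e$ and moved by $g$. Hence $g\notin N(\alpha)$.

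Conversely, let $g$ move $x\in M_{\infty,\alpha}$. Passing to a subsequence, we may assume that $\|\alpha_g(x_n)-x_n\|_\varphi\to3\delta>0$. Take a probability density $p$ on $G$ supported where $\|\alpha_h(x)-x\|_2\le\delta$, and put $y_n=\int p(h)\alpha_h(x_n)\,dh$. This sequence is centralizing by dominated convergence, and it is equicontinuous even in norm. By Fatou's lemma, $\|y-x\|_2\le\delta$. Thus $\liminf_n\|\alpha_g(y_n)-y_n\|_\varphi\ge\delta$, and $g$ moves $(y_n)\in M_{\omega,\alpha}$.
\end{proof}

So central freeness of actions has the same meaning as in \cite{N2}. For abelian $G$, the Rohlin property of \cite{S} requires a unitary eigenvector in $M_{\omega,\alpha}$ for every character. It implies central freeness, since characters separate points. For general groups, we replace eigenvectors by the following notion.

\begin{defi}\label{system}
Let $M\subset P$ be von Neumann algebras and let $\theta\colon Q\to\Aut(P)$ be Borel. A Rohlin system for $\theta$ in $M$ consists of a free measure preserving Borel action of $Q$ on a standard probability space $(X,\mu)$ and a unital *-homomorphism $\Theta\colon L^\infty(X)\to P_\infty$ with the following properties.

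\textup{(1)} Each $\Theta(F)$ is represented by a sequence $(\Theta(F)_n)$ in $M$ which converges weakly to the scalar $\int F\,d\mu$.

\textup{(2)} We have $\theta_q\circ\Theta=\Theta\circ\gamma_q$ for all $q\in Q$, where $(\gamma_qF)(x)=F(q^{-1}x)$.
\end{defi}

When $M=P$ we omit the words ``in $M$''. A Rohlin system for $\theta$ is also one for every inner perturbation of $\theta$.

\section{Classification Theorems}\label{cla}
Let $\alpha$ and $\beta$ be actions of $G$ on $M$. A \emph{cocycle conjugacy} from $\alpha$ to $\beta$ is a pair $(\sigma,z)$, where $\sigma\in\Aut(M)$ and $z$ is a continuous $\beta$-cocycle, such that $\sigma\alpha_g\sigma^{-1}=\Ad z_g\,\beta_g$ for all $g$. It is \emph{strong} if $\sigma\in\cInt(M)$. The homomorphism
\[
[\alpha]\colon G\to\mathcal{O}(M),\qquad g\mapsto[\alpha_g],
\]
is an invariant of strong cocycle conjugacy, and so is $N(\alpha)$.

A factor $M$ is McDuff if $M\cong M\otimes R$. If $M$ is not McDuff, then $\cInt(M)\subset\Cnt(M)$ by \cite[Theorem 2.2.1]{C}. In that case all Borel lifts of a continuous homomorphism $\pi\colon G\to\mathcal{O}(M)$ induce the same action on $M_\infty$, and we denote their common central kernel by $N(\pi)$.

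\begin{theo}\label{main}
Let $G$ be amenable and let $M$ be a factor.

\textup{(1)} Two centrally free actions $\alpha$ and $\beta$ of $G$ on $M$ are strongly cocycle conjugate if and only if $\alpha_g\beta_g^{-1}\in\cInt(M)$ for all $g\in G$.

\textup{(2)} If $M$ is McDuff, then every continuous homomorphism $\pi\colon G\to\mathcal{O}(M)$ equals $[\alpha]$ for a centrally free action $\alpha$.

\textup{(3)} If $M$ is not McDuff, then a continuous homomorphism $\pi\colon G\to\mathcal{O}(M)$ equals $[\alpha]$ for a centrally free action $\alpha$ if and only if $N(\pi)=\{e\}$.
\end{theo}

Amenability cannot be dropped: by \cite{J2}, assertion (1) fails on $R$ for every countable non-amenable group.

We turn to arbitrary actions. Let $N$ be a closed normal subgroup of $G$. An action $\alpha$ of $G$ extends to an action $\tilde\alpha$ on $M\rtimes_\alpha N$ with $\tilde\alpha_g(\lambda^\alpha_n)=\lambda^\alpha_{gng^{-1}}$, where $\lambda^\alpha$ is the canonical unitary representation of $N$. A cocycle conjugacy $(\sigma,z)$ from $\alpha|_N$ to $\beta|_N$ induces an isomorphism
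\[
\Phi_{\sigma,z}\colon M\rtimes_\alpha N\to M\rtimes_\beta N,\qquad x\mapsto\sigma(x),\quad\lambda_n^\alpha\mapsto z_n\lambda_n^\beta .
\]

\begin{theo}\label{rel}
Let $\alpha$ and $\beta$ be actions of $G$ on a factor $M$. Put $N=N(\alpha)$, and assume that $G/N$ is amenable. Then $\alpha$ and $\beta$ are strongly cocycle conjugate if and only if $N(\beta)=N$ and there is a strong cocycle conjugacy $(\sigma,z)$ from $\alpha|_N$ to $\beta|_N$ such that
\begin{equation}\label{relcond}
\Phi_{\sigma,z}\,\tilde\alpha_g\,\Phi_{\sigma,z}^{-1}\,\tilde\beta_g^{-1}\in\cInt(M\rtimes_\beta N,M)\quad\text{for all }g\in G.
\end{equation}
The same holds with the words ``strongly'' and ``strong'' deleted.
\end{theo}

The proofs occupy the rest of this section. In \cite{MT} and \cite{S}, Rohlin towers come from compact quotients of the group or of its open subgroups, and in \cite{N2} they use a compact open subgroup. Neither is available here. Instead we embed a free Gaussian action into the central sequence algebra, and obtain towers from its orbit equivalence relation.

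\subsection{Gaussian Rohlin Systems}
The next proof uses the noncommutative central limit theorem (see \cite{GW}), whose limit is commutative when the state is a trace. Gaussian limits in central sequence algebras have also been used by Gardella \cite{Ga}, for equivariant $\mathcal{Z}$-stability.

\begin{prop}\label{gauss}
Let $M$ be a factor, let $\theta\colon G\to\Aut(M)$ act on $M_\infty$, and put $N=N(\theta)$ and $Q=G/N$. Then there are a free measure preserving action of $Q$ on a standard probability space $(X,\mu)$ and a unital *-homomorphism $\Theta\colon L^\infty(X)\to M_\infty$ such that $\Theta(F)_n\to\int F\,d\mu$ weakly for all $F$, and $\theta_g\circ\Theta=\Theta\circ\gamma_{gN}$ for all $g\in G$.
\end{prop}
\begin{proof}
We may assume that $N\ne G$.

\emph{Step 1: an orthogonal representation.} Let $g\notin N$. Choose a self-adjoint $x\in M_{\infty,\theta}$ moved by $g$, with $\varphi(x_n)=0$ for all $n$. Pass to a subsequence which is still moved by $g$ and along which $\varphi(\theta_h(x_n)x_n)$ converges for $h$ in a countable dense set. By continuity it converges for all $h$. Consider the real linear span of $\{\theta_h(x)\mid h\in G\}$. By \eqref{weak}, any $y,z$ in this span satisfy $\varphi(y_n)\to0$, and the limit $\langle y,z\rangle:=\lim_n\varphi(y_nz_n)$ exists. It is real and symmetric because the sequences are centralizing. We obtain a continuous orthogonal representation of $Q$ in which $gN$ acts nontrivially.

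Since $G\setminus N$ is Lindel\"of, countably many of these representations have a faithful direct sum. List their spaces as $K_1,K_2,\dots$, each one infinitely often. Let $K$ be the algebraic orthogonal direct sum of the $K_j$, and $\overline K$ its completion.

\emph{Step 2: moments.} A \emph{lift} of $y=(y^j)_j\in K$ is a choice of self-adjoint representing sequences $(y^j_n)_n$, identically zero for all but finitely many $j$. Given a lift, $k\in\mathbf{N}$ and indices $\mathbf{n}=(n_{ij})_{i,j\le k}$, put
\[
w_{k,\mathbf{n}}(y):=\prod_{i,j\le k}\exp\bigl(\ii k^{-1/2}y^j_{n_{ij}}\bigr)\in U(M),
\]
with the factors in lexicographic order. Write $\Lim$ for the iterated upper limit $\limsup_k\limsup_{n_{11}}\cdots\limsup_{n_{kk}}$. We claim that for lifts of $y_1,\dots,y_p\in K$ and signs $\epsilon_t=\pm1$,
\begin{equation}\label{clt}
\Lim\Bigl|\varphi\bigl(w_{k,\mathbf{n}}(y_1)^{\epsilon_1}\cdots w_{k,\mathbf{n}}(y_p)^{\epsilon_p}\bigr)-\exp\Bigl(-\tfrac12\bigl\|\textstyle\sum_t\epsilon_ty_t\bigr\|^2\Bigr)\Bigr|=0 .
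\end{equation}

Fix $k$ and put $b^j_n=\prod_{t=1}^p\exp(\ii\epsilon_tk^{-1/2}y^j_{t,n})$. When the innermost index $n_{ij}$ tends to infinity, the $p$ factors carrying this index are centralizing and the other factors are fixed. By \eqref{weak}, these $p$ factors may be collected and replaced by the scalar $\varphi(b^j_{n_{ij}})$. Repeating this, we may replace the moment in \eqref{clt} by $\prod_{i,j}\varphi(b^j_{n_{ij}})$. We have $b_n^j=1$ for all $j$ outside a fixed finite set. For the remaining $j$, Taylor's formula and the symmetry of the inner product give
\[
\limsup_n\Bigl|\varphi(b^j_n)-1+\frac1{2k}\bigl\|\textstyle\sum_t\epsilon_ty^j_t\bigr\|^2\Bigr|\le Ck^{-3/2},
\]
with $C$ independent of $k$. Taking the product over $i$ and $j$ and letting $k\to\infty$ proves \eqref{clt}.

\emph{Step 3: a diagonal sequence.} Let $D\subset K$ be a countable dense additive subgroup, and fix lifts of its elements. Applying $\theta_g$ to a lift of $y$ gives a lift of $gy$, whose unitary is $\theta_g(w_{k,\mathbf{n}}(y))$. So \eqref{clt} and Fatou's lemma give
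\[
\Lim\int_G\Bigl|\varphi\bigl(w_{k,\mathbf{n}}(z)^*\theta_g(w_{k,\mathbf{n}}(y))\bigr)-e^{-\|gy-z\|^2/2}\Bigr|\,dm(g)=0,\qquad y,z\in D.
\]
Also $\Lim\|[w_{k,\mathbf{n}}(y),\psi]\|=0$ for $y\in D$ and $\psi$ in a countable dense subset of $M_*$. Together with \eqref{clt} for elements of $D$, these are countably many nonnegative quantities on which $\Lim$ vanishes. For each $l$, choose $(k,\mathbf{n})$ making the first $l$ of them smaller than $2^{-l}$, and put $w(y)_l=w_{k,\mathbf{n}}(y)$.

Then $w(y)\in U(M_\infty)$ and $\varphi(w(y)_l)\to e^{-\|y\|^2/2}$. Since $\varphi(w(y+z)_l^*w(y)_lw(z)_l)\to1$, the map $w$ is a homomorphism on $D$. Finally, for almost every $g$,
\begin{equation}\label{cov}
\|\theta_g(w(y))-w(z)\|_2^2=2-2e^{-\|gy-z\|^2/2}\quad\text{for all }y,z\in D.
\end{equation}

\emph{Step 4: the embedding.} Let $(X,\mu)$ be the Gaussian space of $\overline K$. The algebra $L^\infty(X)$ is generated by a continuous unitary representation $\mathsf{e}$ of $\overline K$ with $\int\mathsf{e}(y)\,d\mu=e^{-\|y\|^2/2}$, and $Q$ acts by $\gamma_q(\mathsf{e}(y))=\mathsf{e}(qy)$. Extend $w$ and $\mathsf{e}|_D$ to *-homomorphisms on $C^*(D)$. Then $\varphi(w(a)_l)\to\int\mathsf{e}(a)\,d\mu$ for all $a\in C^*(D)$. Hence $\Theta(\mathsf{e}(a)):=w(a)$ is a well-defined $\|\cdot\|_2$-isometric *-homomorphism on a weakly dense $\mathrm{C}^*$-subalgebra of $L^\infty(X)$. By Kaplansky's density theorem and the completeness of the unit ball of $M_\infty$, it extends to $L^\infty(X)$. The weak convergence follows from \eqref{weak}.

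Letting $z\to gy$ in \eqref{cov}, we get $\theta_g\circ\Theta=\Theta\circ\gamma_{gN}$ for almost every $g$. The elements $g$ with this property form a conull subgroup, which must be $G$.

\emph{Step 5: freeness.} Each $K_j$ was repeated infinitely often, so $X=Y^{\mathbf{N}}$ with the diagonal action, where $Q$ acts faithfully on $L^\infty(Y)$. Choose a compact metrizable model of $Y$ with a continuous action and a measure of full support. Almost every point of $Y^{\mathbf{N}}$ is a dense sequence in $Y$. An element fixing such a point fixes $Y$ pointwise, so it is trivial. We restrict to this invariant conull Borel set.
\end{proof}

\subsection{Towers and Averaging}
Let $Q$ act on $(X,\mu)$. A \emph{tower} is a Borel map $f\colon X\to Q$ such that $f_*\mu\ll m$ and
\[
\mu\{x\mid f(qx)\ne qf(x)\}\to0\quad\text{as }q\to e .
\]
Its \emph{error} is $\err(f):=(m\times\mu)\{(q,x)\mid f(qx)\ne qf(x)\}$. The following Rohlin lemma is a consequence of the Connes--Feldman--Weiss theorem.

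\begin{lemm}\label{tower}
A free measure preserving action of an amenable group $Q$ on a standard probability space has towers of arbitrarily small error.
\end{lemm}
\begin{proof}
By \cite{Ke}, there is a Borel set $S\subset X$ meeting every orbit in a nonempty countable set. Let $E$ be the restriction of the orbit relation to $S$. By the Lusin--Novikov theorem, there is a Borel map $t\colon X\to S$ with $t(x)\in Qx$.

Take probability densities $p_n$ for the left Haar measure with $\|p_n(q\,\cdot)-p_n\|_1\to0$ for all $q$. For $y\in S$, let $\nu^n_y$ be the image of $p_n(h)\,dh$ under $h\mapsto t(h^{-1}y)$. These are Borel families of probability measures on the $E$-classes, and $\|\nu^n_y-\nu^n_{y'}\|_1\to0$ for all $(y,y')\in E$. By \cite{CFW} (see \cite[Theorem 10.1]{KM}), a relation with such families is hyperfinite almost everywhere for every quasi-invariant probability measure. We choose one dominating $t_*\mu$. Thus there are finite Borel equivalence relations $E_1\subset E_2\subset\cdots\subset E$ whose union equals $E$ on an invariant conull set.

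Fix a Borel linear order on $S$. Let $t_k(x)$ be the least point in the $E_k$-class of $t(x)$, and define $f_k$ by $x=f_k(x)t_k(x)$. Then $f_k(qx)=qf_k(x)$ exactly when $t_k(qx)=t_k(x)$. For almost every $x$ and every $q$, this holds for all large $k$. Hence $\err(f_k)\to0$.

It remains to check that $f_k$ is a tower. For each $x$, the Borel function $r_x(h)=h^{-1}f_k(hx)$ has countable range, because $S\cap Qx$ is countable. So $\{h\mid f_k(hx)\in A\}$ is null whenever $A\subset Q$ is null. By continuity of translations in measure, we also have $m\{h\mid r_x(qh)\ne r_x(h)\}\to0$ as $q\to e$. Integrating these two statements over $x$ and using the invariance of $\mu$ gives the two required properties.
\end{proof}

Next we transfer estimates from $M\otimes L^\infty(X)$ to $M$. This plays the role of the averaging technique of \cite{MT} and \cite{S}. Let $(X,\Theta)$ be a Rohlin system in $M$ for $\theta\colon Q\to\Aut(P)$.

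Let $(Z,\nu)$ be a finite standard measure space. A \emph{word} over $Z$ is a finite formal product of letters of the following kinds and their inverses:
\begin{itemize}
\item $v_{q(z)}$ or $\Ad v_{q(z)}$, where $q\colon Z\to Q$ is Borel and $q_*\nu\ll m$;
\item $\theta_{q(z)}$, where $q\colon Z\to Q$ is Borel;
\item $u(z)$, where $u\colon Z\to U(P)$ is Borel.
\end{itemize}
A \emph{test} is a pair $(A,B)$, where $A$ is a word and $B$ is either a word or a Borel map $Z\to U(H)$.

A Borel map $v\colon Q\to U(M)$ gives unitaries $A_z(v)$ and $B_z(v)$ on $H$. A Borel map $V\colon Q\times X\to U(M)$ gives unitaries $A_z(V)$ and $B_z(V)$ on $L^2(X,H)$, as follows. We replace $v_q$ and $\Ad v_q$ by the pointwise multiplications by $V(q,\cdot)$ and $\Ad V(q,\cdot)$, replace $\theta_q$ by $\theta_q\otimes\gamma_q$, and tensor the other operators with $1$.

We define $\rho$ on $L^2(X,H)$ by using the vectors $\xi_i\otimes1$. Since $\mu$ is invariant, Borel maps $C,C'\colon X\to U(H)$ satisfy
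\begin{equation}\label{integral}
\rho(C\gamma_q,C'\gamma_q)=\int_X\rho(C(x),C'(x))\,d\mu(x).
\end{equation}
If $C'$ is constant, we may replace $C'\gamma_q$ by $C'$ on the left. We call $\rho(A_z(V),B_z(V))$ the \emph{value} of the test at $V$.

\begin{lemm}\label{transfer}
Given finitely many tests, a Borel map $V\colon Q\times X\to U(M)$ and $\epsilon>0$, there is a Borel map $v\colon Q\to U(M)$ such that each of the tests satisfies
\[
\int_Z\bigl|\rho(A_z(v),B_z(v))-\rho(A_z(V),B_z(V))\bigr|\,d\nu(z)<\epsilon .
\]
If $V$ does not depend on $q$, then $v$ can be chosen constant. This remains true if the action on $X$ is not free.
\end{lemm}
\begin{proof}
If $V^j\to V$ almost everywhere, then $A_z(V^j)\to A_z(V)$ and $B_z(V^j)\to B_z(V)$ strongly for almost every $z$. So we may assume that $V$ is constant on the rectangles formed by a finite Borel partition of $Q$ and a finite Borel partition $\{X_j\}$ of $X$.

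Put $H_\infty=\ell^\infty(\mathbf{N},H)/c_0(\mathbf{N},H)$. By Definition \ref{system}(1), the formula
\[
T(\xi\otimes F)=(\Theta(F)_n\xi)_n
\]
defines a linear map $T\colon L^2(X,H)\to H_\infty$ with $\lim_n\|(T\zeta)_n\|=\|\zeta\|$ for all $\zeta$. Say that a bounded sequence $(C_n)$ in $B(H)$ \emph{represents} an operator $C$ if $(C_n)T=TC$. This relation is preserved by sums, products and exponentials, and by inverses of unitaries.

Since $(\Theta(F)_n)$ is centralizing, the constant sequences $x$ and $JxJ$ represent $x\otimes1$ and $JxJ\otimes1$ for $x\in P$. For the same reason, both $(\Theta(F)_n)$ and $(J\Theta(F)_n^*J)$ represent $1\otimes F$. By Definition \ref{system}(2), the constant sequence $\theta_q$ represents $\theta_q\otimes\gamma_q$.

Write $V(q,x)=\exp(\ii h_{q,j})$ for $x\in X_j$, where $h_{q,j}\in M$ is self-adjoint and a step function of $q$. Choose self-adjoint sequences $(e^j_n)_n$ in $M$ whose classes are $\Theta(1_{X_j})$, and put
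\[
v^n_q:=\exp\Bigl(\frac{\ii}{2}\sum_j(h_{q,j}e^j_n+e^j_nh_{q,j})\Bigr)\in U(M).
\]
Then $(v^n_q)$ and $(\Ad v^n_q)$ represent $V(q,\cdot)$ and $\Ad V(q,\cdot)$. Hence $(A_z(v^n))$ and $(B_z(v^n))$ represent $A_z(V)$ and $B_z(V)$. It follows that
\[
\rho(A_z(v^n),B_z(v^n))\to\rho(A_z(V),B_z(V))
\]
for every $z$. By bounded convergence, $v=v^n$ works for large $n$.
\end{proof}

\subsection{The Intertwining Argument}
Let $Q$ be amenable and let $M\subset P$ be von Neumann algebras. Put $\mathcal{L}=L^0(Q,U(M))$. The Polish group $\mathcal{G}=\mathcal{L}\rtimes\cInt(P,M)$ acts continuously on $L^0(Q,\Aut(P))\times L^0(Q^2,U(P))$ by
\begin{align*}
v\cdot(a,c)&=\bigl(\Ad v_q\,a_q,\ v_qa_q(v_r)c(q,r)v_{qr}^*\bigr),\\
\sigma\cdot(a,c)&=\bigl(\sigma a_q\sigma^{-1},\ \sigma(c(q,r))\bigr).
\end{align*}
If $(a,c)$ is a Borel cocycle action with $a_q(M)=M$ for all $q$, and $w\in U(M)$, then
\begin{equation}\label{cob}
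\Ad w\cdot(a,c)=\partial w\cdot(a,c),\qquad\text{where }(\partial w)_q=wa_q(w^*).
\end{equation}

\begin{prop}\label{cocycle}
Let $(a,c)$ and $(b,d)$ be Borel cocycle actions of $Q$ on $P$, with $a_q(M)=b_q(M)=M$ for all $q$. Suppose that both have Rohlin systems in $M$, and that
\[
b_qa_q^{-1}\in\cInt(P,M),\qquad d(q,r)c(q,r)^*\in M\qquad\text{for all }q,r\in Q.
\]
Then $(a,c)$ and $(b,d)$ lie in the same $\mathcal{G}$-orbit.
\end{prop}

We first prove two lemmas under these hypotheses. Both are Shapiro type arguments, in the tradition of \cite{C}, \cite{O}, \cite{Ki} and \cite{MT}.

\begin{lemm}\label{dense}
The point $(b,d)$ lies in the closure of $\mathcal{L}\cdot(a,c)$.
\end{lemm}
\begin{proof}
Take a Rohlin system for $a$ and a tower $f$. Using a countable dense subset of $U(M)$, choose Borel maps $u^k\colon Q\to U(M)$ with $\Ad u^k_q\to b_qa_q^{-1}$ for every $q$. Since $\Ad c(q,r)^*\,a_q=a_{qr}a_r^{-1}$, we have
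\[
\Gamma^k_{q,r}:=\Ad\bigl(u^k_{qr}c(q,r)^*\bigr)\,a_q\,\Ad (u^k_r)^*\ \longrightarrow\ b_{qr}b_r^{-1}=\Ad d(q,r)^*\,b_q .
\]
Define
\[
V^k(q,x):=d(q,r)\,u^k_{qr}\,c(q,r)^*\,a_q(u^k_r)^*,\qquad\text{where }r=q^{-1}f(x).
\]
This unitary lies in $M$, because $c(q,r)$ normalizes $M$ and $d(q,r)c(q,r)^*\in M$. For all $(q,x)$,
\[
\Ad V^k(q,x)\,a_q=\Ad d(q,r)\,\Gamma^k_{q,r}\to b_q .
\]

Now let $q,r\in Q$, and let $x$ satisfy $f(q^{-1}x)=q^{-1}f(x)$. Write $f(x)=qrt$. We use the identities
\[
a_qa_r(u^k_t)^*\,c(q,r)\,a_{qr}(u^k_t)=c(q,r),\qquad a_q(c(r,t))^*c(q,r)c(qr,t)=c(q,rt).
\]
They give
\begin{align*}
V^k(q,x)\,a_q\bigl(V^k(r,q^{-1}x)\bigr)\,c(q,r)\,V^k(qr,x)^*
&=d(q,rt)\,\Gamma^k_{q,rt}(d(r,t))\,d(qr,t)^*\\
&\to b_q(d(r,t))\,d(q,rt)\,d(qr,t)^*,
\end{align*}
and the limit is $d(q,r)$.

Consider the tests $(\Ad v_q\,a_q,\,b_q)$ over $(Q,m)$ and $(v_qa_q(v_r)c(q,r)v_{qr}^*,\,d(q,r))$ over $(Q^2,m\times m)$. By \eqref{integral}, the integrals of their values at $V^k$ have upper limits $0$ and at most $8\err(f)$, respectively. Lemmas \ref{tower} and \ref{transfer} complete the proof.
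\end{proof}

\begin{lemm}\label{local}
For each neighborhood $\mathcal{V}$ of $1$ in $\mathcal{G}$, there is an open neighborhood $O$ of $(a,c)$ such that $O\cap\mathcal{L}\cdot(a,c)\subset\mathcal{V}\cdot(a,c)$.
\end{lemm}
\begin{proof}
Suppose not. Then there are Borel maps $v^k\colon Q\to U(M)$ such that the points $v^k\cdot(a,c)$ converge to $(a,c)$ and lie outside $\mathcal{V}\cdot(a,c)$. We may assume that the convergence holds almost everywhere. Then $\Ad v^k_q\to\id$ for almost every $q$, and for almost every $(q,r)$,
\begin{equation}\label{approx}
v^k_qa_q(v^k_r)(v^k_{qr})^*=\bigl(v^k_qa_q(v^k_r)c(q,r)(v^k_{qr})^*\bigr)\Ad v^k_{qr}(c(q,r)^*)\to1 .
\end{equation}

Choose $\epsilon>0$ so that $u\sigma\in\mathcal{V}$ whenever $u\in\mathcal{L}$ and $\sigma\in\cInt(P,M)$ satisfy $\int\rho(u_q,1)\,dm<\epsilon$ and $\rho(\sigma,1)<\epsilon$. Take a tower $f$ with $8\err(f)<\epsilon$, and put $W^k(x)=v^k_{f(x)}$. Since $f_*\mu\ll m$, we have $\int\rho(\Ad W^k(x),1)\,d\mu\to0$. For the same reason, \eqref{approx} gives
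\[
\limsup_k\iint\rho\bigl(v^k_q\,a_q(W^k(x))\,W^k(qx)^*,1\bigr)\,d\mu(x)\,dm(q)\le8\err(f)<\epsilon .
\]
Fix a large $k$. By Lemma \ref{transfer}, there is $w\in U(M)$ with $\rho(\Ad w,1)<\epsilon$ such that $u_q:=v^k_qa_q(w)w^*$ satisfies $\int\rho(u_q,1)\,dm<\epsilon$. Now $v^k=u\,\partial w$. By \eqref{cob}, we get $v^k\cdot(a,c)=u\cdot\Ad w\cdot(a,c)\in\mathcal{V}\cdot(a,c)$, a contradiction.
\end{proof}

What remains is the Evans--Kishimoto argument \cite{EK}. We give it in the abstract form familiar from Effros' theorem on Polish group actions \cite{E}.

\begin{proof}[Proof of Proposition \ref{cocycle}]
Put $x=(a,c)$ and $y=(b,d)$. By \eqref{cob}, $\mathcal{L}x$ is dense in $\mathcal{G}x$, and likewise for $y$. The hypotheses are symmetric, so by Lemma \ref{dense} the two orbits have the same closure $Y$. By Lemma \ref{local}, for $p\in\{x,y\}$ and every neighborhood $\mathcal{V}$ of $1$, the set $\overline{\mathcal{V}p}$ is a neighborhood of $p$ in $Y$. Conjugating $\mathcal{V}$, we see that this holds for all $p\in\mathcal{G}x\cup\mathcal{G}y$.

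Fix a metric on $Y$ and a complete metric on $\mathcal{G}$. Let $B_n(g)$ be the open ball of radius $2^{-n}$ around $g\in\mathcal{G}$. Then $\overline{B_n(g)x}$ is a neighborhood of $gx$ in $Y$, and likewise for $y$. We construct $g_n,h_n\in\mathcal{G}$ with $h_ny\in\overline{B_n(g_n)x}$.

Put $g_0=1$, and choose $h_0$ by the density of $\mathcal{G}y$. Given $g_n$ and $h_n$, choose $g_{n+1}\in B_n(g_n)$ such that $g_{n+1}x$ lies in $\overline{B_n(h_n)y}$ and within $2^{-n}$ of $h_ny$. Then choose $h_{n+1}\in B_n(h_n)$ with $h_{n+1}y\in\overline{B_{n+1}(g_{n+1})x}$. Both sequences are Cauchy, and their limits satisfy $gx=hy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rel} and of Theorem \ref{main}(1)]
Let $(\sigma,z)$ be a cocycle conjugacy from $\alpha$ to $\beta$. Then $N(\beta)=N$, because inner automorphisms act trivially on $M_\infty$. The cocycle identity gives $\Phi\tilde\alpha_g\Phi^{-1}=\Ad z_g\,\tilde\beta_g$ for $\Phi=\Phi_{\sigma,z|_N}$. This proves necessity.

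Conversely, suppose that $N(\beta)=N$ and that \eqref{relcond} holds. Put $Q=G/N$ and $P=M\rtimes_\beta N$, and write
\[
\alpha'_g=\Phi_{\sigma,z}\tilde\alpha_g\Phi_{\sigma,z}^{-1},\qquad\lambda_n=\lambda^\beta_n,\qquad\lambda'_n=z_n\lambda_n .
\]
Then $\alpha'_n=\Ad\lambda'_n$ and $\alpha'_g(\lambda'_n)=\lambda'_{gng^{-1}}$ for $n\in N$ and $g\in G$. Choose a Borel section $s\colon Q\to G$, and put $n(q,r)=s(q)s(r)s(qr)^{-1}$. We obtain two Borel cocycle actions of $Q$ on $P$:
\[
a_q=\alpha'_{s(q)},\quad c(q,r)=\lambda'_{n(q,r)},\qquad b_q=\tilde\beta_{s(q)},\quad d(q,r)=\lambda_{n(q,r)} .
\]
They preserve $M$, and they satisfy $b_qa_q^{-1}\in\cInt(P,M)$ and $d(q,r)c(q,r)^*\in M$.

We check that they have Rohlin systems in $M$. By Proposition \ref{gauss}, it suffices to show that an $N$-fixed element $(x_k)$ of $M_\infty$ is centralizing in the crossed product by $N$. We do this for $\beta$; the proof for $\alpha$ is the same. The standard form of $P$ is $L^2(N,L^2(M))$, where $x\in M$ acts on the left and on the right by
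\[
(x\zeta)(n)=\beta_{n^{-1}}(x)\zeta(n),\qquad(\zeta x)(n)=\zeta(n)x
\]
(see \cite{H2}). Hence, by dominated convergence,
\[
\|x_k\zeta-\zeta x_k\|^2=\int_N\|\beta_{n^{-1}}(x_k)\zeta(n)-\zeta(n)x_k\|^2\,dn\to0 .
\]

Proposition \ref{cocycle} now gives $\sigma'\in\cInt(P,M)$ and a Borel map $v\colon Q\to U(M)$ with $(b,d)=v\cdot\sigma'\cdot(a,c)$ almost everywhere. We have $\sigma'(\lambda'_n)\lambda_n^*\in M$, since this holds for $\sigma'=\Ad w$ with $w\in U(M)$ and passes to limits. Replace $\alpha'$ and $\lambda'$ by $\sigma'\alpha'\sigma'^{-1}$ and $\sigma'(\lambda')$, and change $(a,c)$ accordingly. Then $(b,d)=v\cdot(a,c)$ almost everywhere. Define
\[
u_{ns(q)}:=\lambda_nv_q(\lambda'_n)^*\in U(M),\qquad n\in N,\ q\in Q.
\]
The bijection $(n,q)\mapsto ns(q)$ preserves the Haar measure classes. So $\Ad u_g\,\alpha'_g=\tilde\beta_g$ for almost every $g$. Let $g=n_1s(q)$ and $h=n_2s(r)$, and put $n_3=n_1s(q)n_2s(q)^{-1}$. Then $gh=n_3\,n(q,r)s(qr)$, and for almost every $(g,h)$,
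\[
u_g\alpha'_g(u_h)=\lambda_{n_3}v_qa_q(v_r)(\lambda'_{n_3})^*=\lambda_{n_3}d(q,r)v_{qr}c(q,r)^*(\lambda'_{n_3})^*=u_{gh}.
\]
Apply Moore's theorem to $g\mapsto(u_g,\alpha'_g|_M)\in U(M)\rtimes\Aut(M)$. After a change on a null set, $u$ is a continuous $\alpha'|_M$-cocycle. By continuity,
\[
\beta_g=\Ad u_g\,\sigma_1\alpha_g\sigma_1^{-1}\quad\text{for all }g\in G,\qquad\text{where }\sigma_1=\sigma'|_M\circ\sigma .
\]
If $\sigma$ is approximately inner, so is $\sigma_1$. This proves Theorem \ref{rel}. Its case $N=\{e\}$ gives Theorem \ref{main}(1).
\end{proof}

\subsection{Lifts and Cohomology Vanishing}
A Borel lift of a homomorphism into $\mathcal{O}(M)$ need not be multiplicative even modulo inner automorphisms. We correct it by an iteration which uses two towers at each step.

\begin{prop}\label{lift}
Let $G$ be amenable and let $\pi\colon G\to\mathcal{O}(M)$ be a continuous homomorphism. If some Borel lift of $\pi$ has a Rohlin system, then $\pi=[\alpha]$ for an action $\alpha$.
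\end{prop}
\begin{proof}
For a Borel map $\theta\colon G\to\Aut(M)$, put $\Delta_\theta(g,h)=\rho(\theta_g,\theta_{gh}\theta_h^{-1})$.

\textbf{Claim.} Let $\theta$ be a Borel lift of $\pi$ with a Rohlin system $(X,\Theta)$. Let $f$ be a tower, $\nu\ll m$ a finite measure, and $\epsilon>0$. Then there is a Borel map $v\colon G\to U(M)$ such that $\theta'_g=\Ad v_g\,\theta_g$ satisfies
\[
\int\rho(\theta'_g,\theta_g)\,dm\le\int\Delta_\theta\,d(m\times f_*\mu)+8\err(f)+\epsilon,\qquad
\int\Delta_{\theta'}\,d(m\times\nu)\le\epsilon .
\]

To prove the claim, take a second tower $f'$ and put
\[
B(x):=\theta_{f(x)}\,\theta_{f(x)^{-1}f'(x)} .
\]
Then $[B(x)]=\pi(f'(x))$. Call $(g,x)$ \emph{good} if $f'(gx)=gf'(x)$. Put $\kappa(g,x)=B(gx)B(x)^{-1}$ if $(g,x)$ is good, and $\kappa(g,x)=\theta_g$ otherwise. In both cases $[\kappa(g,x)]=\pi(g)$. Hence there are Borel maps $V^k\colon G\times X\to U(M)$ with $\Ad V^k(g,gx)\,\theta_g\to\kappa(g,x)$ for all $(g,x)$.

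Regard $\theta'_g=\Ad v_g\,\theta_g$ as a word. Consider the tests $(\theta'_g,\theta_g)$ over $(G,m)$ and $(\theta'_g,\theta'_{gh}\theta_h'^{-1})$ over $(G^2,m\times\nu)$. By \eqref{integral}, their values at $V^k$ converge to
\[
\int_X\rho(\kappa(g,x),\theta_g)\,d\mu(x)\quad\text{and}\quad
\int_X\rho\bigl(\kappa(g,hx),\kappa(gh,x)\kappa(h,x)^{-1}\bigr)\,d\mu(x).
\]
If $(g,x)$ is good and $f(gx)=gf(x)$, the second factors of $B(gx)$ and $B(x)$ coincide. Then $\kappa(g,x)=\theta_{gf(x)}\theta_{f(x)}^{-1}$, and the first integrand is $\Delta_\theta(g,f(x))$. The remaining pairs $(g,x)$ have measure at most $\err(f)+\err(f')$.

The second integrand vanishes if $(h,x)$ and $(g,hx)$ are good. Since $\nu\ll m$, the $m\times\nu\times\mu$-measure of the remaining triples tends to $0$ with $\err(f')$. Choose $\err(f')$ small, then $k$ large, and apply Lemma \ref{transfer}. This proves the claim.

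Let $\theta^0$ be the given lift. Its Rohlin system serves for all its inner perturbations. Choose towers $f_n$ with $\err(f_n)<4^{-n}$. Construct $\theta^{n+1}$ from $\theta^n$ by the claim, with $f=f_n$, $\nu=m+(f_{n+1})_*\mu$ and $\epsilon=4^{-n-1}$. For $n\ge1$, we get
\[
\int\rho(\theta^{n+1}_g,\theta^n_g)\,dm\le10\cdot4^{-n},\qquad\int\Delta_{\theta^n}\,d(m\times m)\le4^{-n}.
\]
Since $\sqrt\rho$ is complete, $\theta^n_g$ converges in $\Aut(M)$ for almost every $g$. The limit is multiplicative almost everywhere, so it agrees almost everywhere with an action $\alpha$. We have $[\alpha_g]=\pi(g)$ almost everywhere, hence everywhere by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2) and (3)]
Suppose that $M$ is not McDuff. Every action $\alpha$ with $[\alpha]=\pi$ has $N(\alpha)=N(\pi)$. If $N(\pi)=\{e\}$, such an action exists by Propositions \ref{gauss} and \ref{lift}. This proves (3).

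Now let $M=M_0\otimes R$, with $R=\bigotimes_{\mathbf{N}}M_2(\mathbf{C})$ and trace $\tau$. Choose isomorphisms $\psi_n\colon R\to R\otimes R$ such that $\psi_n(x)=x\otimes1$ on the first $n$ tensor factors. Put $\Psi_n=\id\otimes\psi_n\colon M\to M\otimes R$. Then $\|(\phi\otimes\tau)\circ\Psi_n-\phi\|\to0$ for all $\phi\in M_*$. Hence
\[
\Psi_n^{-1}(\sigma\otimes\sigma')\Psi_n\to\sigma\quad\text{for all }\sigma\in\Aut(M),\ \sigma'\in\Aut(R).
\]
Every automorphism of $R$ is approximately inner, so $\Psi_1^{-1}\Psi_n\in\cInt(M)$. Therefore
\begin{equation}\label{absorb}
[\Psi_1^{-1}(\sigma\otimes\sigma')\Psi_1]=[\sigma].
\end{equation}

The group $G$ acts faithfully on $R$, for example by Bogoliubov automorphisms of the Clifford algebra of $L^2_{\mathbf{R}}(G\times\mathbf{N})$. Let $\eta$ be the infinite tensor power of such an action. It is centrally free, as we see by placing a fixed element in the $n$-th tensor factor. So $\eta$ has a Rohlin system by Proposition \ref{gauss}.

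Let $\theta$ be any Borel lift of $\pi$. By \eqref{absorb}, $\Psi_1^{-1}(\theta\otimes\eta)\Psi_1$ is again a Borel lift of $\pi$, and it inherits a Rohlin system from $\eta$. Proposition \ref{lift} gives an action $\alpha^0$ with $[\alpha^0]=\pi$. Then $\alpha=\Psi_1^{-1}(\alpha^0\otimes\eta)\Psi_1$ is centrally free, and $[\alpha]=\pi$ by \eqref{absorb}.
\end{proof}

In \cite{MT}, \cite{S} and \cite{N2}, $2$-cohomology vanishing is proved before the classification. Here it is a consequence.

\begin{coro}
Let $(\theta,c)$ be a Borel cocycle action of an amenable group $G$ on a factor $M$, with $N(\theta)=\{e\}$. Then there is a Borel map $v\colon G\to U(M)$ such that $v_g\theta_g(v_h)c(g,h)v_{gh}^*=1$ for almost every $(g,h)$.
\end{coro}
\begin{proof}
The Borel homomorphism $g\mapsto[\theta_g]$ is continuous. By Theorem \ref{main}(2) or (3), it equals $[\alpha]$ for a centrally free action $\alpha$. Propositions \ref{gauss} and \ref{cocycle}, with $P=M$, give $v$ and $\sigma$ such that $v\cdot(\theta,c)=\sigma\cdot(\alpha,1)$.
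\end{proof}

\subsection{The Central Kernel}
Restricting an action to a subgroup enlarges its equicontinuous central sequence algebra. One might therefore hope to apply Theorem \ref{rel} again to $\alpha|_N$. The next proposition shows that the reduction is complete after one step.

\begin{prop}\label{kernel}
Let $\alpha$ be an action on a factor $M$, put $N=N(\alpha)$, and assume that $G/N$ is amenable. Then $N(\alpha|_N)=N$. In particular, if $N$ is discrete, then $N=\{g\in G\mid\alpha_g\in\Cnt(M)\}$.
\end{prop}
\begin{proof}
Suppose that $N$ acts nontrivially on $M_{\infty,\alpha|_N}$. This algebra is spanned by exponentials of self-adjoint elements, so it contains a sequence of unitaries $(w_k)$ which is not fixed. By \eqref{weak}, centralizing sequences of unitaries satisfy
\[
\rho(\sigma(u_k),\sigma(u'_k))-2\|u_k-u'_k\|_\varphi^2\to0\quad\text{for all }\sigma\in\Aut(M).
\]
Passing to a subsequence, we may assume that $\delta(n)=\lim_k\rho(\alpha_n(w_k),w_k)$ exists for all $n\in N$ and is not identically zero. It is continuous on $N$, and $\delta(e)=0$. Put $\delta=8$ on $G\setminus N$.

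Take $(X,\Theta)$ from Proposition \ref{gauss}, a tower $f\colon X\to G/N$ and a Borel section $s\colon G/N\to G$. Put $\phi=s\circ f$ and $W^k(x)=\alpha_{\phi(x)}(w_k)$. Then $\int\rho(\Ad W^k(x),1)\,d\mu\to0$. For $g\in G$,
\[
\limsup_k\int\rho\bigl(\alpha_g(W^k(x)),W^k(gx)\bigr)\,d\mu\le E(g):=\int\delta\bigl(\phi(gx)^{-1}g\phi(x)\bigr)\,d\mu ,
\]
and for $g\in N$ the integrals on the left converge to $E(g)$.

As $g\to e$, the argument of $\delta$ tends to $e$ in measure. Since $f$ is a tower, it also lies in $N$ outside a set whose measure tends to $0$. Hence $E(g)\to0$. On the other hand, $E(n_1)>0$ for some $n_1\in N$. Otherwise $\delta$ would vanish on a conjugate of a countable dense subset of $N$.

Apply Lemma \ref{transfer} to the group $G$ and the map $W^k$, with $\epsilon=2^{-k}$. Use the test $(\Ad w,1)$ over a point, and the test $(\alpha_g(w),w)$ over $G$ with the measure $m$ plus a point mass at $n_1$. We obtain a centralizing sequence of unitaries $w'$ such that $\alpha_{n_1}(w')\ne w'$ and $2\|\alpha_g(w')-w'\|_2^2\le E(g)$ for almost every $g$. The function $g\mapsto\|\alpha_g(w')-w'\|_2$ is subadditive, and every element close to $e$ is a product of two elements close to $e$ outside the exceptional null set. Hence $w'\in M_{\infty,\alpha}$, which contradicts $n_1\in N$.

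If $N$ is discrete, then $M_{\infty,\alpha|_N}=M_\infty$. This gives the last assertion.
\end{proof}

\section{Examples}\label{ex}
We first make Theorem \ref{rel} explicit when the central kernel acts by inner automorphisms. Suppose that $\alpha_n=\Ad u_n$ for $n\in N$, where $u\colon N\to U(M)$ is Borel. Define scalar functions $\chi_1$ and $\chi_2$ by
\[
\alpha_g(u_n)=\chi_1(g,n)u_{gng^{-1}},\qquad u_nu_{n'}=\chi_2(n,n')u_{nn'} .
\]
Up to the choice of $u$, this pair is the characteristic invariant of Jones \cite{J1} and Ocneanu \cite{O}.

\begin{exam}
Let $\alpha$ and $\beta$ be actions on a factor $M$ with the same central kernel $N$. Suppose that $G/N$ is amenable and that $\alpha_n$ and $\beta_n$ are inner for all $n\in N$. Then $\alpha$ and $\beta$ are strongly cocycle conjugate if and only if $[\alpha]=[\beta]$ and their characteristic invariants agree.
\end{exam}
\begin{proof}
If $(\sigma,z)$ is a cocycle conjugacy, then $z_n^*\sigma(u_n)$ implements $\beta_n$ and has the same pair $(\chi_1,\chi_2)$ as $u$. This gives necessity.

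Conversely, let $u$ and $u'$ implement $\alpha|_N$ and $\beta|_N$ with the same pair. Then $z_n=u_n(u'_n)^*$ is a Borel, hence continuous, $\beta|_N$-cocycle. So $(\id,z)$ is a strong cocycle conjugacy of the restrictions. The isomorphism $\Phi=\Phi_{\id,z}$ maps $u_n^*\lambda^\alpha_n$ to $t_n=(u'_n)^*\lambda_n^\beta$. Conjugating the regular representation by $n\mapsto u'_n$ shows that $M\rtimes_\beta N=M\otimes\{t_n\}''$. Both $\Phi\tilde\alpha_g\Phi^{-1}$ and $\tilde\beta_g$ map $t_n$ to $\overline{\chi_1(g,n)}\,t_{gng^{-1}}$. Hence the automorphism in \eqref{relcond} is $\alpha_g\beta_g^{-1}\otimes\id$, and Theorem \ref{rel} applies.
\end{proof}

On a non-McDuff factor, it suffices to assume that one of the two actions is centrally free. For abelian groups, the following construction appears in \cite{S}.

\begin{exam}
Let a nontrivial amenable group $G$ act faithfully on $L^\infty(Y,\mu)$, preserving the probability measure $\mu$. Let $M=L^\infty(Y^{\mathbf{Z}})\rtimes\mathbf{F}_2$, where both generators act by the shift, and let $\alpha$ be the extension of the diagonal action of $G$ which fixes $\mathbf{F}_2$. Then every action $\beta$ with $[\beta]=[\alpha]$ is strongly cocycle conjugate to $\alpha$.
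\end{exam}
\begin{proof}
The algebra $M$ is a non-McDuff $\mathrm{II}_1$ factor (see \cite[Section 4]{S}). For a real function $F\in L^\infty(Y)$ of mean zero, put $w_n(y)=\exp\bigl(\ii n^{-1/2}\sum_{j=1}^nF(y_j)\bigr)$. These unitaries are asymptotically shift invariant, hence centralizing. By the classical central limit theorem,
\[
\|\alpha_g(w)-w\|_2^2=2-2\exp\bigl(-\|\gamma_gF-F\|_2^2/2\bigr).
\]
So $\alpha$ is centrally free. Since $\cInt(M)\subset\Cnt(M)$, so is $\beta$. Now apply Theorem \ref{main}.
\end{proof}

Finally, central freeness in Theorem \ref{main}(1) cannot be weakened to the pointwise condition that $\alpha_g\notin\Cnt(M)$ for $g\ne e$. This is shown by flows fixing a Cartan subalgebra, of the kind studied by Kawahigashi \cite{Kw}.

\begin{exam}
There is a flow $\alpha$ on $R$ with $\alpha_t\notin\Cnt(R)$ for all $t\neq0$ which is not cocycle conjugate to $\alpha\otimes\id_R$. Its central kernel is $\mathbf{R}$.
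\end{exam}
\begin{proof}
Represent a nontrivial weakly mixing probability measure preserving flow as the flow under a function $r\ge c>0$ over an ergodic transformation of $Y$. Let $R=L^\infty(Y)\rtimes\mathbf{Z}$, with canonical unitary $U$. Let $\alpha_t$ fix $L^\infty(Y)$ and map $U$ to $Ue^{\ii tr}$. If $\alpha_t$ is inner, then $e^{\ii tr}$ is a coboundary, so $t$ is an eigenvalue of the given flow and $t=0$. Recall that $\Cnt(R)$ consists of the inner automorphisms \cite{C}.

The algebra $R\rtimes_\alpha\mathbf{R}\cong L^\infty(Y\times\mathbf{R})\rtimes\mathbf{Z}$ is of type I, because the skew product by $r$ has a fundamental domain. The crossed product of $\alpha\otimes\id_R$ is its tensor product with $R$, which is not of type I. So the two flows are not cocycle conjugate.

By Theorem \ref{main}(1), $N(\alpha)\ne\{0\}$. By Proposition \ref{kernel}, $N(\alpha)$ is then not discrete, so it equals $\mathbf{R}$.
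\end{proof}

\end{document}
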